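\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}

\title{Shannon's Edge-Coloring Bound Holds Online\\ under Vertex Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online edge coloring of general multigraphs whose vertices arrive in adversarial order. Offline, Shannon's theorem (1949) says that $3\Delta/2$ colors suffice for maximum degree $\Delta$, and this is tight. Online, greedy uses $2\Delta-1$ colors, and prior techniques give about $1.9\Delta$ [SW ICALP'21]. Multigraphs are known to be harder online than offline, even when they are bipartite [NSW SODA'25].

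We show that Shannon's bound is nevertheless attainable online: a randomized algorithm uses $(3/2+o(1))\Delta$ colors whenever $\Delta=\omega(\log n)$. This follows from an optimal online rounding scheme for fractional matchings in general graphs, which matches every edge $e$ with probability exactly $\frac23x_e$. The scheme hides its matching inside a larger set of marked vertices, and keeps the marks mutually independent at all times.
\end{abstract}

\section{Introduction}

Consider a multigraph on $n$ vertices with known maximum degree $\Delta$. Its vertices arrive one at a time, each with its edges to earlier vertices. An online algorithm must color these edges at once and permanently, giving different colors to edges that share an endpoint. How many colors does it need?

The greedy algorithm uses $2\Delta-1$, and Bar-Noy, Motwani and Naor \cite{BMN92} showed that this cannot be improved when $\Delta$ is small compared with $n$. For \emph{simple} graphs of larger degree, online algorithms have now caught up with the offline theorems. Cohen, Peng and Wajc \cite{CPW19} matched K\H{o}nig's bound for bipartite graphs under one-sided arrivals, up to a factor $1+o(1)$. Blikstad, Svensson, Vintan and Wajc did the same for Vizing's bound, even under edge arrivals \cite{BSVW24}. They then removed the randomization, first with ratio $\frac{e}{e-1}$ for bipartite graphs \cite{BSVW25a} and later with ratio $1+o(1)$ in general \cite{BSVW25b}.

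Multigraphs, which arise in the problem's application to switch scheduling \cite{AMSZ03}, behave differently. Naor, Srinivasan and Wajc \cite{NSW25} showed that K\H{o}nig's theorem \emph{fails} online for them: bipartite multigraphs need about $1.207\Delta$ colors online, however large $\Delta$ is. General multigraphs add a second obstacle. A triangle with $\Delta/2$ parallel edges on each side needs $3\Delta/2$ colors even offline, and Shannon \cite{Sha49} proved that this is the worst case. One might expect the two losses to compound. The best bound we know from prior work is about $1.9\Delta$, via the rounding scheme of Saberi and Wajc \cite{SW21}.

We show that the losses do not compound at all.

\begin{theorem}\label{thm:main}
There is a randomized online algorithm that edge-colors $n$-vertex multigraphs of known maximum degree $\Delta$, under vertex arrivals chosen by an oblivious adversary, using w.h.p.
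\[
\tfrac32\Delta+O\big(\Delta^{3/4}\log^{1/4}(n\Delta)\big)
\]
colors. This is $(\frac32+o(1))\Delta$ for $\Delta=\omega(\log n)$. For $\Delta=\omega(n^2\log n)$, there is a deterministic online algorithm using $(\frac32+o(1))\Delta$ colors.
\end{theorem}

The constant $3/2$ is optimal, even offline. The theorem follows from a rounding result with no lower-order terms and no assumption on degrees.

\begin{theorem}\label{thm:round}
Suppose a fractional matching $x$ of a general graph is revealed under vertex arrivals. There is an online algorithm that outputs a matching $M$ with $\Pr[e\in M]=\frac23x_e$ for every edge $e$.
\end{theorem}

The previous ratio in this model was about $0.526$ \cite{SW21}. The triangle with $x\equiv\frac12$ shows that $2/3$ is optimal, again even offline.

Two questions remain open. We do not know whether Theorem~\ref{thm:main} extends to edge arrivals, or whether it holds deterministically for all $\Delta=\omega(\log n)$.

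\subsection{Overview of our approach}

Write $p_e=\frac23x_e$, and call the sum of $p_e$ over the edges revealed so far at a vertex its \emph{load}. A vertex of load $m\le\frac23$ is matched with probability $m$. A new vertex may have to find a free neighbor with probability $\frac23$, although each neighbor is free with probability barely above $\frac13$. We therefore need to control correlations.

\paragraph{Twins.}
The endpoints of an isolated edge are always matched together, and a later vertex may be adjacent to both. So the negative correlation used for one-sided bipartite arrivals is unavailable. Worse, whether a new vertex is matched depends on its neighbors, and it passes their correlations on to later vertices.

\paragraph{Independent marks.}
We do not track these correlations. Instead we \emph{mark} every matched vertex, and some free ones, so that the marks are exactly independent. A vertex of load $m$ is marked with probability $u(m)$. An isolated edge forces $u(m)^2\ge m$. To serve the third vertex of a triangle from unmarked neighbors, we need $u(\frac13)^2\le\frac13$. The two requirements just meet. Since the invariant is a product distribution, the whole analysis reduces to a single arrival.

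\paragraph{Three kinds of neighbors.}
An arrival must turn one product distribution into another while matching each edge with the right probability. If a neighbor ends up marked with certainty, its old mark is erased, so we can match it by contention resolution without leaving any correlation behind. The time-reversed argument handles neighbors that start out unmarked with certainty. For neighbors far from both extremes, we interpolate between the two distributions. This gives an explicit flow on the hypercube that marks only one vertex at a time. We then show that \emph{every} neighbor is a random mixture of these three kinds.

\paragraph{Recycling.}
Near $m=\frac13$ the function $\sqrt m$ has slope below one, so there a vertex must be matched faster than it is marked. We make up the difference by occasionally probing a marked neighbor and matching it if it is free. The marks never depend on the outcome of a probe, and the probe's success probability depends only on known marginals.

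\subsection{Related work}

Online rounding of arbitrary fractional matchings was formalized in \cite{NSW25}, who obtained ratio $0.652$ for one-sided bipartite arrivals and proved an upper bound of $2\sqrt2-2$. Harris, Li, Raju and Valieva \cite{HLRV26} raised the ratio in that model to $0.68$. These algorithms rely on all arrivals being on one side. For general graphs, the closest work is \cite{SW21}. Ratio $1-o(1)$ is possible when all $x_e$ are $o(1)$ \cite{BSVW24}, a condition that parallel edges destroy.

We borrow several ideas. Giving up a free vertex or color in order to preserve independence, and then resolving contention at the arriving vertex, is the approach of \cite{NSW25,BSVW25a}. Contention resolution itself is due to Feige and Vondr\'ak \cite{FV06}. Covering a dependent random set by an independent one is a classical device in probability \cite{LSS97}; here the covering must be maintained online. The reduction from coloring to rounding follows \cite{CPW19,NSW25}, and we include a proof for completeness.

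\section{Preliminaries}

\paragraph{Problem definition and notation.}
Multigraphs have no loops, and vertices are numbered by arrival. In the rounding problem, vertex $t$ arrives with values $x_{it}\ge0$ for $i<t$. These are fixed in advance but unknown to the algorithm, and they sum to at most one at every vertex. The algorithm may match $t$ to one free earlier vertex. We call $p_{it}=\frac23x_{it}$ the edge's \emph{demand}, and write $m_i\le\frac23$ for the current load of $i$.

\paragraph{Contention resolution.}
We use the following form, from \cite{FV06,BC21}; see \cite[Section 2]{NSW25}.

\begin{lemma}\label{lem:crs}
Let $R\subseteq[k]$ contain each $i$ independently with probability $r_i$. Suppose $w\ge0$ satisfies $\sum_{i\in I}w_i\le1-\prod_{i\in I}(1-r_i)$ for all $I\subseteq[k]$. Then a polynomial-time randomized algorithm, given $R$, selects at most one element of $R$, and selects each $i$ with probability exactly $w_i$.
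\end{lemma}

\paragraph{Concentration.}
We need only the bounded differences inequality.

\begin{lemma}[\cite{McD89}]\label{lem:mcd}
If $Y$ is a function of $k$ independent variables, each of which can change it by at most one, then $\Pr[Y\ge\E Y+s]\le e^{-2s^2/k}$ for $s\ge0$.
\end{lemma}

\paragraph{The marking curve.}
Let $\gamma=\sqrt3/2$, and define
\[
u(m)=\begin{cases}\sqrt m&0\le m\le\frac13,\\[2pt]
\max\big\{\gamma(m+\frac13),\ e^{-\frac53(\frac23-m)}\big\}&\frac13\le m\le\frac23,\end{cases}
\qquad\quad \sigma(m)=u(m)-m.
\]
The line $\gamma(m+\frac13)$ is the tangent to $\sqrt m$ at $\frac13$. By convexity, the exponential crosses it exactly once in $[\frac13,\frac23]$, at a point $m_1\in(0.364,0.3647)$, and is the larger of the two after $m_1$. All decimal bounds in this paper are evaluations of elementary functions, rounded in the safe direction.

\begin{fact}\label{fact:u}
\begin{enumerate}
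\item[(a)] If $m<m'$, then $u(m')-u(m)\ge\gamma(m'-m)$ and $u(m')^2-u(m)^2\ge m'-m$.
\item[(b)] $\sigma$ increases on $[0,\frac14]$, decreases on $[\frac14,m_1]$ and increases on $[m_1,\frac23]$. It is at least $0.2398$ on $[\frac14,\frac23]$.
\item[(c)] $m/u(m)$ increases on $(0,\frac35]$, and is always below $0.671$.
\end{enumerate}
\end{fact}
\begin{proof}
Differentiate each branch, noting that $u>0.6$ on the last one. For the constants, $\sigma(m_1)\ge\gamma(0.3647+\frac13)-0.3647>0.2398$, and the maximum of $m/u(m)$ is $\frac35e^{1/9}$.
\end{proof}

For an arrival of total demand $P\in(0,\frac23]$ we use the parameter
\[
b=b(P)=\begin{cases}\beta(P):=-\ln(1-\sqrt P)/P&P\le0.365,\\ 2.54&P>0.365.\end{cases}
\]

\begin{fact}\label{fact:b}
We have $b\ge\frac52$, and for all $y\in[0,P]$,
\[
\text{(a) } u(P)(1-e^{-by})\ge y,\qquad
\text{(b) } 1-\sigma(P)-y\le e^{-by},\qquad
\text{(c) } 1-e^{-by}\le u(y).
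\]
\end{fact}
\begin{proof}
As a function of $s=\sqrt P$, $\beta=\sum_{k\ge1}s^{k-2}/k$ is convex and has negative derivative at $s=\frac23$. So $\beta$ decreases on $(0,\frac49]$, and $\beta(0.365)>2.538$. By concavity, it suffices to check (a) at $y=P$.

Let $P\le0.365$, so that $e^{-bP}=1-\sqrt P$. Then (a) follows from $u(P)\ge\sqrt P$, and (c) from $b\le\beta(y)$. As $be^{-bP}\ge2.538(1-\sqrt{0.365})>1$, the function $e^{-by}+y$ decreases on $[0,P]$. Its value at $P$ is at least $1-\sigma(P)$, which gives (b).

Let $P>0.365$. At $y=P$, (a) reads $\sigma(P)(e^{bP}-1)/P\ge1$, and the left side is at least $0.2398\cdot4.18>1$. Also $e^{-by}+y\ge(1+\ln b)/b>1-0.2398$ for all $y$. This gives (b), and (c) for $y\ge\frac14$. For $y<\frac14$, (c) follows from $b<\beta(\frac14)\le\beta(y)$.
\end{proof}

Finally, convexity of $\ln\frac{1+p}{1-p}$ and $\ln5<\frac53$ give
\begin{equation}\label{eq:basic}
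\frac{1+p}{1-p}\le e^{5p/2},\quad\text{that is,}\quad 1-e^{-5p/2}\ge\frac{2p}{1+p},\qquad\text{for }0\le p\le\tfrac23.
\end{equation}

\section{An Optimal Rounding Scheme}

Our algorithm keeps a matching $M$ and a mark $Z_i\in\{0,1\}$ for each vertex that has arrived. Our main technical result is the following strengthening of Theorem~\ref{thm:round}.

\begin{theorem}\label{thm:inv}
After every arrival, Algorithm~\ref{alg:round} satisfies:
\begin{enumerate}
\item[(I1)] $M$ is a matching, and $\Pr[e\in M]=p_e$ for every revealed edge $e$;
\item[(I2)] every matched vertex is marked;
\item[(I3)] the marks are mutually independent, with $\Pr[Z_i=1]=u(m_i)$.
\end{enumerate}
\end{theorem}

Fix an arriving vertex $t$. Let $N$ be the set of its earlier neighbors, with demands $p_i>0$. Let $P=\sum_{i\in N}p_i$ and $b=b(P)$. We first describe the three kinds of neighbors that we can handle directly. Below, $q$ and $q'$ are the probabilities of being marked before and after the arrival, and $\lambda$ is the probability of being probed when marked.

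\begin{definition}\label{def:type}
A \emph{type} for demand $p$ is a triple $(q,q',\lambda)$ of one of the following kinds.
\begin{itemize}
\item \emph{Final:} $(\eta(p),1,0)$, where $\eta(p)=\max\{e^{-5p/3},\gamma(1-p)\}$.
\item \emph{Fresh:} $(0,1-e^{-bp},0)$.
\item \emph{Regular:} $0<q\le q'<1$, and
\begin{enumerate}
\item[(R1)] $1-q'\ge e^{-5p/2}(1-q)$;
\item[(R2)] either $\lambda=0$ and $\ln\frac{q'}q\le bp$, or $0\le\lambda\le\frac35p$ and $\ln\frac{q'}q+\frac53\lambda\le\frac52p$.
\end{enumerate}
\end{itemize}
\end{definition}

\begin{lemma}[One step]\label{lem:step}
Suppose each $i\in N$ has a type $(q_i,q_i',\lambda_i)$ for demand $p_i$, and the marks $Z=(Z_i)_{i\in N}$ are independent with $\Pr[Z_i=1]=q_i$. There is a randomized procedure that reads only $Z$, outputs new marks $Z_i'\ge Z_i$ and $Z_t'$, and performs at most one action, ``take $i$'' or ``probe $i$'', such that:
\begin{enumerate}
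\item[(a)] the new marks are independent, with $\Pr[Z_i'=1]=q_i'$ and $\Pr[Z_t'=1]=u(P)$;
\item[(b)] any action implies $Z_t'=1$, and taking $i$ implies $Z_i=0$ and $Z_i'=1$;
\item[(c)] $i$ is taken with probability $q_i'-q_i$ if it is regular, and $p_i$ otherwise;
\item[(d)] $\Pr[\text{probe }i\mid Z]=\lambda_iZ_i$.
\end{enumerate}
\end{lemma}

Under the invariants, a marked vertex of load $m$ is free with conditional probability $\varphi(m):=1-m/u(m)$. We set $\varphi(0)=1$.

\begin{lemma}[Mixtures]\label{lem:mix}
Let $m\ge0$ and $0<p\le P$, with $m+p\le\frac23$. There is a distribution on at most two types for demand $p$ such that $\E[q]=u(m)$, $\E[q']\le u(m+p)$, and each regular type in its support satisfies
\begin{equation}\label{eq:credit}
q'-q+\lambda q\,\varphi(m)=p.
\end{equation}
\end{lemma}

We prove these lemmas in Sections~\ref{sec:step} and~\ref{sec:mix}. Algorithm~\ref{alg:round} combines them.

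\begin{algorithm}[ht]
\caption{Online Rounding}\label{alg:round}
\begin{algorithmic}[1]
\For{each arriving vertex $t$} \Comment{If $N=\emptyset$, just set $Z_t\gets0$.}
\For{each $i\in N$}
\State Let $\pi_i$ be the distribution given by Lemma~\ref{lem:mix} for $(m_i,p_i)$.
\State Draw a type $T_i$, giving $(q,q',\lambda)$ probability proportional to $\pi_i(q,q',\lambda)\,q^{Z_i}(1-q)^{1-Z_i}$.
\EndFor
\State Run the procedure of Lemma~\ref{lem:step} with these types, and adopt the new marks.
\If{it takes $i$, or it probes $i$ and $i$ is free} add $\{i,t\}$ to $M$.
\EndIf
\State Independently mark each unmarked $i\in N$ with probability $\frac{u(m_i+p_i)-\E_{\pi_i}[q']}{1-\E_{\pi_i}[q']}$.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Assume the invariants hold before $t$ arrives. By (I3) and Bayes' rule, the types $T_i$ are independent with laws $\pi_i$. Given the types, the marks on $N$ are independent with probabilities $q_i$. So Lemma~\ref{lem:step} applies, conditionally on the types.

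Average part (a) over the independent types. Since $\Pr[Z'_t=1]$ does not depend on the types, the new marks on $N\cup\{t\}$ are independent, with probabilities $\E_{\pi_i}[q']$ and $u(P)$. The last line of the algorithm raises the former to $u(m_i+p_i)$. These marks depend only on the old marks on $N$ and on fresh randomness, so they are independent of the marks outside $N$. This proves (I3).

A taken vertex was unmarked, and hence free. Together with parts (b) and (d), this shows that $M$ remains a matching and that (I2) holds.

It remains to compute the probability of adding $\{i,t\}$. Given $Z$, the types and the action are independent of the old matching. By (d), the probability of probing $i$ given the entire past is therefore $Z_i\,\E_{\pi_i}[\lambda q]/u(m_i)$, read as zero if $m_i=0$. Vertex $i$ is marked and free with probability $u(m_i)\varphi(m_i)$. So it is probed while free with probability $\E_{\pi_i}[\lambda q]\,\varphi(m_i)$. Adding the probability in (c) and using \eqref{eq:credit} gives exactly $p_i$.
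\end{proof}

\subsection{Proof that One Arrival Preserves Independence}\label{sec:step}

We begin with two inequalities. The first lets us apply contention resolution to the final vertices.

\begin{lemma}\label{lem:hall}
If positive demands $p_i$ have sum $z\le\frac23$, then $\prod_i\eta(p_i)\le H(z):=\frac{1-2z/3}{1+z}$.
\end{lemma}
\begin{proof}
The function $J(z)=H(z)e^{5z/3}$ has logarithmic derivative $\frac53-\frac5{3+z-2z^2}$. So it increases up to $z=\frac12$ and then decreases. As $J(0)=1$ and $J(\frac23)=e^{10/9}/3>1$, we have $J\ge1$.

Call $p_i$ \emph{large} if $\eta(p_i)>e^{-5p_i/3}$. A large demand exceeds $\frac23-m_1>0.3$, so there are at most two. If there are none, the claim is $J(z)\ge1$.

If there is one, say $p$, it suffices to show $\gamma(1-p)e^{5p/3}\le\min\{J(p),J(\frac23)\}$. The first bound is $\gamma p^2-\frac23p+1-\gamma\ge0$, and this quadratic has negative discriminant. For the second, the left side is maximized at $p=\frac25$, where the bound follows from $\frac95\gamma<1.559<e^{4/9}$.

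If there are two, with sum $z_2$, the AM--GM inequality bounds the product by
\[
\tfrac34(1-z_2/2)^2e^{-5(z-z_2)/3}\le\tfrac34(1-z/2)^2,
\]
since $(1-z/2)^2e^{5z/3}$ increases on $[0,\frac23]$. Finally, $\frac34(1-z/2)^2\le H(z)$ rearranges to $(3z-2)(3z^2-7z+6)\le0$, which holds.
\end{proof}

Let $R\subseteq N$ be the set of regular vertices. Let $o$ and $f$ be the total demands of the final and the fresh vertices, and put $\kappa=1-u(P)+f\in[0,1]$. For a vector of marks $\xi\in\{0,1\}^R$, define
\[
S(\xi)=\prod_{i:\,\xi_i=0}\frac{1-q_i'}{1-q_i},\qquad
D(\xi)=\prod_{i:\,\xi_i=1}\frac{q_i'}{q_i},\qquad
\Lambda(\xi)=\sum_{i:\,\xi_i=1}\lambda_i.
\]
The second inequality ensures that the probabilities used by our procedure sum to at most one.

\begin{lemma}\label{lem:room}
For every $\xi$, we have $\frac12(1-S)(1+D)+\kappa SD+\Lambda+o\le1$.
\end{lemma}
\begin{proof}
Let $s=\sum_{\xi_i=0}p_i$, $z=o+\sum_{\xi_i=1}p_i$ and $y=s+z=P-f$. Then $\kappa=1-\sigma(P)-y\le e^{-by}$ by Fact~\ref{fact:b}(b), and $e^{-5s/2}\le S\le1$ by (R1). Define
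\[
G(d,\ell)=\tfrac12(1-S)(1+d)+\kappa Sd+\ell.
\]
This function is affine and nondecreasing in $(d,\ell)$, and hence convex in $(\ln d,\ell)$. By (R2), the point $(\ln D,\Lambda+o)$ is coordinatewise at most a convex combination of $(bz,0)$, $(\frac32z,\frac35z)$ and $(0,z)$. It suffices to show that $G\le1$ at these three points.

\emph{The first point.} Since $\kappa e^{bz}\le1$, the value $G(e^{bz},0)$ is nonincreasing in $S$. So here we may replace $S$ by $e^{-bs}$. With $E=e^{by}$ we then have $e^{bz}=ES$, and
\[
2\big(1-G(e^{bz},0)\big)=1-(E-1)S+(1-2\kappa)ES^2.
\]
If $E\le3$, then $\kappa E\le1$ shows that this is at least $(1-S)(1-(E-2)S)\ge0$.

If $E>3$, then $P>0.365$, since otherwise $E\le1/(1-\sqrt P)<3$. Thus $b=2.54$ and $y>y_0:=\ln3/2.54>m_1$. The quadratic in $S$ is nonnegative if its discriminant is nonpositive, that is, if $\cosh(by)+4\kappa\le3$. By Fact~\ref{fact:u}(b) and the tangent to the exponential branch at $\frac12$,
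\[
\kappa\le1-u(y)\le1-0.757\big(1+\tfrac53(y-\tfrac12)\big).
\]
Substituting this bound makes $\cosh(by)+4\kappa$ a convex function of $y$. It is below $2.98$ at $y_0$ and below $2.95$ at $\frac23$, as required.

\emph{The other two points.} We may assume $z>0$. Put $\rho=(1-\kappa)S$, so that $G(1,\ell)=1-\rho+\ell$. Let $\theta=\frac{1-e^{-z}}{1-e^{-5z/2}}\in[\frac25,1]$. Then $e^{3z/2}=(1-\theta)e^{5z/2}+\theta$, and so
\[
G\big(e^{3z/2},\tfrac35z\big)\le(1-\theta)\,G(e^{bz},0)+\theta\,G\big(1,\tfrac{3z}{5\theta}\big).
\]
Both points are therefore settled once we show $\rho\ge\max\{z,\frac{3z}{5\theta}\}$. We use that $\rho\ge(\sigma(P)+y)e^{-5(y-z)/2}$, and that $ye^{-5y/2}$ increases up to $y=\frac25$ and then decreases.

If $y\le\frac25$, then $\sigma(P)\ge\min\{P,0.2398\}\ge y/2$. Hence $\rho\ge\frac32z$, which suffices.

If $y>\frac25$, then $\sigma(P)+y\ge u(y)\ge1.49y$ by Fact~\ref{fact:u}. Hence
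\[
\rho\ge1.49\cdot\tfrac23e^{-5/3}\cdot e^{5z/2}\ge0.187e^{5z/2}\ge z.
\]
Also, with $r=e^{-5z/2}$, the bound $1-e^{-z}\ge ze^{-z/2}$ gives $z/\theta\le e^{5z/2}r^{4/5}(1-r)$. The maximum of $r^{4/5}(1-r)$, at $r=\frac49$, is below $0.3$. So $\frac{3z}{5\theta}\le0.18e^{5z/2}\le\rho$.
\end{proof}

We can now construct the procedure.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
The procedure has three stages.

\emph{Stage 1: probes and final vertices.} Let $\Lambda^*=\sum_{i\in R}\lambda_i\le\frac35(\frac23-o)$. Pick at most one regular vertex, picking $i$ with probability $\lambda_i$, and probe it if it is marked. This gives (d).

If no vertex was picked, use Lemma~\ref{lem:crs} to take an unmarked final vertex, with $w_i=p_i/(1-\Lambda^*)$. To check its hypothesis, consider a set of final vertices of total demand $z\le o$. Then $1-\Lambda^*\ge\frac35(1+z)$. So their $w_i$ sum to at most $\frac{5z}{3(1+z)}=1-H(z)$, and Lemma~\ref{lem:hall} applies. In every case, mark all final vertices.

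Each final $i$ is taken with probability $p_i$. Given the marks $\xi$ on $R$, no action has occurred with probability exactly $1-o-\Lambda(\xi)\ge\frac13$.

\emph{Stage 2: regular vertices.} For $\tau\in[0,1]$, let $\mu_i^\tau$ be the Bernoulli law with mean $q_i+\tau(q_i'-q_i)$, and let $\mu^\tau=\prod_{i\in R}\mu_i^\tau$. For $\xi_i=0$, define the flow
\[
F_i(\xi)=(q_i'-q_i)\int_0^1\prod_{j\in R\setminus\{i\}}\mu_j^\tau(\xi_j)\,d\tau.
\]
Write $\mathbf1_i$ for the $i$th unit vector. Integrating the derivative of $\mu^\tau(\xi)$ gives
\begin{equation}\label{eq:flow}
\mu^1(\xi)=\mu^0(\xi)-\sum_{i:\,\xi_i=0}F_i(\xi)+\sum_{i:\,\xi_i=1}F_i(\xi-\mathbf1_i).
\end{equation}
To bound the outflow from $\xi$, let $S_\tau$ and $D_\tau$ be the products of $\mu_i^\tau(\xi_i)/\mu_i^0(\xi_i)$ over the unmarked and the marked $i\in R$, respectively. Each is a product of nonnegative affine functions that are monotone in the same direction, so each is convex in $\tau$. Therefore
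\begin{align*}
\sum_{i:\,\xi_i=0}\frac{F_i(\xi)}{\mu^0(\xi)}
=\int_0^1D_\tau\,(-dS_\tau)
&\le\int_0^1\big(1+\tau(D-1)\big)(-dS_\tau)\\
&=1-S+(D-1)\int_0^1(S_\tau-S)\,d\tau\ \le\ \tfrac12(1-S)(1+D).
\end{align*}
If no action has occurred yet, do at most one of the following:
\begin{itemize}
\item take and mark an unmarked $i\in R$, with probability $\dfrac{F_i(\xi)/\mu^0(\xi)}{1-o-\Lambda(\xi)}$;
\item declare $t$ \emph{open}, with probability $\dfrac{\kappa S(\xi)D(\xi)}{1-o-\Lambda(\xi)}$.
\end{itemize}
These probabilities sum to at most one by Lemma~\ref{lem:room}. Vertex $i$ is taken with probability $\sum_{\xi:\,\xi_i=0}F_i(\xi)=q_i'-q_i$. By \eqref{eq:flow}, the new marks $\xi'$ on $R$ have law $\mu^1$. When $t$ is open the marks on $R$ are unchanged, so
\[
\Pr[\xi'=\xi\text{ and }t\text{ is open}]=\mu^0(\xi)\,\kappa S(\xi)D(\xi)=\kappa\,\mu^1(\xi).
\]
Thus $t$ is open with probability $\kappa$, independently of $\xi'$.

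\emph{Stage 3: fresh vertices and $t$.} Consider the following auxiliary experiment. Independently mark $t$ with probability $u(P)$, and each fresh $i$ with probability $1-e^{-bp_i}$. If $t$ is marked, use Lemma~\ref{lem:crs} to select a marked fresh vertex, with $w_i=p_i/u(P)$. The hypothesis holds by Fact~\ref{fact:b}(a). Let $W$ be the event that $t$ is unmarked or some vertex is selected. Then $\Pr[W]=1-u(P)+f=\kappa$.

Run this experiment conditioned on $W$ if $t$ is open, and on the complement of $W$ otherwise. Adopt its marks, and take the selected vertex, if any. Because $t$ is open with probability $\Pr[W]$, independently of $\xi'$, the outcome has the experiment's unconditioned law and is independent of $\xi'$. The new marks of the final vertices are constant. This proves (a) and completes (c).

If an action occurred in an earlier stage, then $t$ is not open. So $t$ is marked and no second action occurs. This proves (b).
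\end{proof}

The integrals above are of univariate polynomials, and rejection sampling implements Stage~3 with at most two trials in expectation. So Algorithm~\ref{alg:round} runs in expected polynomial time, given exact real arithmetic and elementary functions.

\subsection{Proof that Every Neighbor Is a Mixture of Types}\label{sec:mix}

Fix $m$ and $p$ as in Lemma~\ref{lem:mix}, and write $\varphi=\varphi(m)$. For $\delta\in\{0.9,1\}$, let
\[
A_\delta=\frac{\delta p}{1-e^{-5p/2}},\qquad A_\delta'=A_\delta-\delta p=\frac{\delta p}{e^{5p/2}-1}.
\]
Let $B_\delta$ be the triple with $q=1-A_\delta$, $q'=1-A_\delta'$ and $\lambda=(1-\delta)p/(q\varphi)$. It satisfies \eqref{eq:credit}, and it satisfies (R1) with equality.

\begin{lemma}\label{lem:B}
$B_1$ is a regular type. If $p\le0.48$, then so is $B_{0.9}$, and it has $\ln(q'/q)\le\frac53p$.
\end{lemma}
\begin{proof}
For $B_1$, \eqref{eq:basic} gives $q\ge\frac{1-p}2$. Hence $q'/q\le\frac{1+p}{1-p}\le e^{bp}$.

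For $B_{0.9}$, both $q$ and $q+q'=2-0.9p\coth(5p/4)$ decrease with $p$. So $\frac1p\ln\frac{q'}q=\frac2p\artanh\frac{0.9p}{q+q'}$ increases with $p$. On each interval below, we bound this quantity and $q$ at the right endpoint. We bound $\varphi$ at the left endpoint, using $m\le\frac23-p$ and Fact~\ref{fact:u}(c).
\begin{center}
\begin{tabular}{ccccc}
\toprule
$p$&$q\ge$&$\varphi\ge$&$\lambda/p\le$&$\frac1p\ln\frac{q'}q\le$\\
\midrule
$(0,\ 1/4]$&0.515&0.329&0.591&1.448\\
$[1/4,\ 1/3]$&0.469&0.367&0.582&1.483\\
$[1/3,\ 0.4]$&0.430&0.422&0.552&1.520\\
$[0.4,\ 0.48]$&0.381&0.483&0.544&1.577\\
\bottomrule
\end{tabular}
\end{center}
Every row satisfies the second alternative of (R2), and the last column is below $\frac53$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Let $a=1-u(m)$ and $a'=1-u(m+p)$ be the probabilities of being unmarked before and after the arrival. Let $\delta=0.9$ if $p\le0.48$, and $\delta=1$ otherwise. Put $g=1-e^{-bp}$ and $q_0=p(1-g)/g$. We distinguish three cases.

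\medskip\noindent\textbf{Case 1: $u(m)\le q_0$.}
By \eqref{eq:basic}, $g\ge\frac{2p}{1+p}$. The triple $(q_0,q_0+p,0)$ has $q'/q=e^{bp}$. It also has $q'=p/g\le\frac{1+p}2$, so $\frac{1-q}{1-q'}\le\frac{1+p}{1-p}$ and (R1) holds. It is therefore regular, and it satisfies \eqref{eq:credit}.

Give this type weight $u(m)/q_0$, and give the remaining weight to the fresh type. Then
\[
\E[q']=g+\frac{\chi}{1-g}\,u(m),\qquad\text{where }\chi=1-g^2/p.
\]
If $\chi\le0$, this is at most $g\le u(p)\le u(m+p)$, by Fact~\ref{fact:b}(c). Otherwise, $g\ge\frac{2p}{1+p}$ gives $\chi\le(1-g)^2$, and so $\frac{g^2}p+\frac{\chi^2}{(1-g)^2}\le1$. Cauchy--Schwarz and Fact~\ref{fact:u}(a) now give $\E[q']\le\sqrt{p+u(m)^2}\le u(m+p)$.

\medskip\noindent\textbf{Case 2: $u(m)>q_0$ and $a\ge A_\delta$.}
Let $h=\min\{p,\ a-a',\ a(1-e^{-5p/2})\}$.

If $h=p$, use the single type $(u(m),u(m)+p,0)$. It satisfies (R1) by the definition of $h$, and (R2) because $u(m)>q_0$.

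If $h=a(1-e^{-5p/2})<p$, then $A_\delta\le a<A_1$, so $\delta=0.9$. Mix $B_{0.9}$ and $B_1$ so that $\E[1-q]=a$. Then $\E[1-q']=ae^{-5p/2}=a-h\ge a'$.

Otherwise $h=a-a'<p$. Use the single triple
\[
q=u(m),\qquad q'=u(m+p),\qquad\lambda=(p-h)/\sigma(m).
\]
It satisfies \eqref{eq:credit} and (R1), and we must check (R2). We have $\sigma(m+p)<\sigma(m)$, so Fact~\ref{fact:u}(b) gives $0.2398\le\sigma(m+p)<\sigma(m)\le\frac14$. Since $\sigma(0.15)<0.2398$ and $\sigma(0.48)>\frac14$, it follows that $m>0.15$ and $m+p<0.48$. In particular, $p<\frac13$.

Let $r=h/p$. By Fact~\ref{fact:u}(a), $r\in[\gamma,1)$ and $\frac{h}{q+q'}=\frac{h^2}{q'^2-q^2}\le r^2p<\frac13$. Convexity of $\artanh$ then gives
\[
\ln\frac{q'}q=2\artanh\frac h{q+q'}\le3\ln2\cdot r^2p,
\qquad\text{while}\qquad
\frac\lambda p\le\frac{1-r}{0.2398}<\frac35.
\]
The function $3\ln2\cdot r^2+\frac53\cdot\frac{1-r}{0.2398}$ is convex, and is below $2.491$ at both $r=\gamma$ and $r=1$. So (R2) holds.

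\medskip\noindent\textbf{Case 3: $u(m)>q_0$ and $a<A_\delta$.}
We have $u(m)\le u(\frac23-p)\le\eta(p)$. So we can mix the final type and $B_\delta$ to get $\E[1-q]=a$. It suffices to find $C_0$ and $C_1>0$ with
\begin{equation}\label{eq:line}
a\ge C_0+C_1a',\qquad 1-\eta(p)\le C_0,\qquad A_\delta\le C_0+C_1A_\delta'.
\end{equation}
Indeed, the last two inequalities give $a\le C_0+C_1\E[1-q']$, and then the first gives $\E[1-q']\ge a'$.

If $m\ge m_1$, take $C_1=e^{-5p/3}$ and $C_0=1-C_1$. The first inequality is an equality, and the second holds by the definition of $\eta$. The third follows from Lemma~\ref{lem:B}, as $p<\frac13$.

Now let $m<m_1$. We claim that $m+p\ge\frac13$. This is clear if $p>0.48$. Otherwise, $A'_{0.9}\le0.36$ gives $a'\le a-\gamma p<A_{0.9}'+(0.9-\gamma)p<0.38<1-u(\frac13)$. Hence $u(m+p)$ is at least the exponential branch, which means that
\begin{equation}\label{eq:rest}
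\tfrac23-m\ge p-\tfrac35\ln(1-a').
\end{equation}

If $p>0.48$, then $u(m)=\sqrt m\le m+\frac14$, and \eqref{eq:rest} gives $a\ge p+\frac1{12}+\frac35a'$. Take $C_0=p+\frac1{12}$ and $C_1=\frac35$. The other two inequalities in \eqref{eq:line} follow from $(1-\gamma)(1-p)<\frac1{12}$ and $A_1'<0.207<\frac5{24}$.

Finally, let $p\le0.48$. Combining $u(m)\le\gamma(m+\frac13)$ with \eqref{eq:rest} gives
\[
a\ge\gamma p+\psi(a'),\qquad\text{where }\psi(s)=1-\gamma-\tfrac35\gamma\ln(1-s).
\]
The function $\psi$ is convex. Its tangent at a point $s_0$, with coefficients rounded down, is a lower bound $c_0+c_1s$ for $s\ge0$. Take $C_0=\gamma p+c_0$ and $C_1=c_1$. Then \eqref{eq:line} holds provided that both
\[
X=1-\eta(p)-\gamma p\qquad\text{and}\qquad Y=(1-c_1)A_{0.9}'+(0.9-\gamma)p
\]
are at most $c_0$. We have $X\le1-\gamma$. We also have $X\le1-e^{-5p/3}-\gamma p$, which increases on $[0,\frac14]$. Moreover, $Y$ is convex in $p$. Evaluating at the endpoints gives the following bounds, which complete the proof.
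\begin{center}
\begin{tabular}{cccccc}
\toprule
$p$&$s_0$&$c_0$&$c_1$&$X\le$&$Y\le$\\
\midrule
$(0,\ 0.15]$&$0.3$&0.0966&0.742&0.0913&0.0929\\
$[0.15,\ 0.25]$&$1/6$&0.1247&0.623&0.1243&0.1170\\
$[0.25,\ 0.48]$&$0$&$1-\gamma>0.1339$&0.519&$1-\gamma$&0.1332\\
\bottomrule
\end{tabular}
\end{center}
\end{proof}

This establishes Theorem~\ref{thm:inv}, and with it Theorem~\ref{thm:round}.

\subsection{From Rounding to Edge Coloring}

Each matching produced by Algorithm~\ref{alg:round} serves as one color class. We run the algorithm in small batches, so that it rarely picks a pair of vertices more often than that pair's multiplicity.

\begin{lemma}\label{lem:color}
Let $0<\eps\le\frac1{10}$ and $\eps^2\Delta\ge1$. There is an online edge-coloring algorithm that, on each fixed input, uses at most $(\frac32+9\eps)\Delta$ colors with probability at least $1-3n\Delta e^{-2\eps^4\Delta}$.
\end{lemma}
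\begin{proof}
Let $k=\lceil\eps^2\Delta\rceil$ and $\Delta_j=\Delta-j(\frac23-2\eps)k$. Let $J$ be the first index with $\Delta_J<\eps\Delta$. Then $\Delta_J>0$, so $Jk\le\Delta/(\frac23-2\eps)\le3\Delta$.

Let $G_0$ be the input. For $j<J$, phase $j$ receives a multigraph $G_j$, in which each pair $e$ has some multiplicity $\nu_e$. It runs $k$ independent copies of Algorithm~\ref{alg:round} on $x_e=\nu_e/\Delta_j$, each with its own new color. When a copy matches $e$, it gives its color to an uncolored parallel edge of $e$, if one remains. The uncolored edges form $G_{j+1}$. We color $G_J$ greedily with a separate palette.

Each arriving vertex passes through all phases in order, so this is an online algorithm. If an arrival would raise a degree in $G_j$ above $\Delta_j$, phase $j$ stops and passes on all further edges. The coloring is always proper.

Condition on the randomness of the phases before $j$. This fixes $G_j$; suppose its maximum degree is at most $\Delta_j$. Let $\theta=\frac{2k}{3\Delta_j}\le\frac43\eps$. For a pair $e$ with $\nu_e\ge1$, the number $K_e$ of copies that match $e$ is binomial with mean $\theta\nu_e$. The number of its edges that get colored is
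\[
\min\{\nu_e,K_e\}\ge K_e-\frac{K_e(K_e-1)}{2\nu_e},
\]
which has expectation at least $(\theta-\theta^2/2)\nu_e$. So every vertex has expected degree in $G_{j+1}$ at most
\[
(1-\theta+\theta^2/2)\Delta_j\le\Delta_j-(\tfrac23-\eps)k=\Delta_{j+1}-\eps k.
\]
Changing one copy's matching changes this degree by at most one. By Lemma~\ref{lem:mcd}, the degree exceeds $\Delta_{j+1}$ with probability at most $e^{-2\eps^2k}\le e^{-2\eps^4\Delta}$.

A union bound over vertices and phases shows that all the degree bounds hold with the claimed probability. In that event we use at most $Jk+2\eps\Delta\le(\frac32+9\eps)\Delta$ colors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\eps=(2\ln(n\Delta)/\Delta)^{1/4}$. If $\eps>\frac1{10}$, greedy already uses at most $(\frac32+9\eps)\Delta$ colors. Otherwise, Lemma~\ref{lem:color} gives this bound with probability at least $1-3(n\Delta)^{-3}$.

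For the deterministic statement, take $\eps=(n^2\ln(2\Delta)/\Delta)^{1/4}$, which is $o(1)$ when $\Delta=\omega(n^2\log n)$. There are at most $(\Delta+1)^{n^2/2}$ inputs, and each fails with probability at most $3n\Delta(2\Delta)^{-2n^2}$. So some fixed choice of the algorithm's randomness succeeds on all of them.
\end{proof}

\end{document}
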